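\documentclass[a4paper,11pt,reqno]{article}
\usepackage[english]{babel}
\usepackage{fullpage,enumerate,amsmath,amssymb,amsthm,hyperref}
\newcommand{\PP}{\mathbb P}\newcommand{\E}{\mathbb E}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\RR}{\mathbb R}
\newcommand{\DD}{\mathbb D}\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathcal R}\newcommand{\lr}{\leftrightarrow}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\hm}{hm}\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{\textbf{Harmonic measure from infinity and the cover time\\ of mated-CRT maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the leading order of the extreme effective resistances of the mated-CRT map, for every $\gamma\in(0,2)$. This has two consequences. First, we prove a conjecture of Berestycki and van Engelenburg: the probability that the walk conditioned to avoid the root hits a distant vertex has as its set of limit points a deterministic interval $[a,\frac12+\frac\gamma4]$, where $0<a\le\frac12-\frac\gamma4$. Second, we prove laws of large numbers for the maximum of the Gaussian free field and for the cover time of the wired map, an analogue for random planar maps of the Dembo--Peres--Rosen--Zeitouni theorem. The constants come from a KPZ-type formula, cut off at an exponent that governs microscopic traps. For small $\gamma$ the traps matter, and $a$ is strictly smaller than Liouville quantum gravity predicts.
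\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Background and main results}

Fix $\gamma\in(0,2)$ and put $Q=2/\gamma+\gamma/2$. Let $Z=(Z^1,Z^2)$ be a two-sided Brownian motion whose coordinates have correlation $-\cos(\pi\gamma^2/4)$, and let $m_x\in\RR^2$ be the coordinatewise minimum of $Z$ on $[x-1,x]$. The \textbf{mated-CRT map} $G$ has vertex set $\ZZ$ and root $0$. Consecutive vertices are joined by one edge. Other pairs $x<x'$ are joined by one edge for each $i\in\{1,2\}$ such that $\max(m^i_x,m^i_{x'})<m^i_k$ for all $x<k<x'$. This recurrent planar triangulation is a basic discretisation of $\gamma$-Liouville quantum gravity (LQG).

Berestycki and van Engelenburg \cite{BvE} showed that $G$ has a unique potential kernel and a harmonic measure from infinity. One can therefore condition the random walk never to return to the root. Let $\widehat q(y)$ be the probability that the conditioned walk ever hits $y$. On $\ZZ^2$ this tends to $1/2$ as $y\to\infty$ \cite{Popov}, and the corresponding question for random maps was a motivation for \cite{BvE}. There it is proved that $\limsup\widehat q<1$ on $G$. It is conjectured (Conjecture 9.2 and the discussion after it) that $\liminf \widehat q$ and $\limsup \widehat q$ are deterministic and lie in $(0,\frac12)$ and $(\frac12,1)$ respectively. The other main question left open in \cite{BvE}, the Aldous--Lyons conjecture on spanning trees, was settled in \cite{vEH}.

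The conjecture concerns the most extreme effective resistances $\R$ in the map, and these also govern its cover time. Two constants are needed to describe them. The first is the \textbf{conductivity} $\sigma\in(0,\infty)$: in the LQG embedding with fine mesh, a round annulus whose radii have ratio $e^s$ has resistance close to $s/(2\pi\sigma)$ (Proposition \ref{P:sigma}). For the second, call an integer interval $[i,j]$ a \textbf{bubble} if $i$ and $j$ are joined by a double edge. The vertices strictly between them then have no neighbours outside $[i,j]$. Let
\[
\mathsf p(t)=\PP\big(\text{there is a bubble $[i,j]$ with $i<0<j$ and }\R(0\lr\{i,j\})\ge t\big).
\]
We show in Proposition \ref{P:kappa} that $\kappa_0=-\lim t^{-1}\log\mathsf p(t)$ exists in $(0,\infty)$, and we call $\kappa=\kappa_0/(2\pi\sigma)$ the \textbf{trap exponent}. Set
\[
\psi(\lambda)=\frac{Q-\sqrt{Q^2-4-2\lambda}}{\gamma},\qquad
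\lambda_1=\min\{\kappa,2(Q-2)\},\qquad \lambda_2=\min\{\kappa,2-8/Q^2\},
\]
\[
r_-=\frac{1}{\gamma(Q+2)},\qquad r_+=\frac{\psi(\lambda_1)}{\lambda_1},\qquad \mathfrak m=\frac{\psi(\lambda_2)}{\sqrt{2\lambda_2}}.
\]

\begin{theorem}\label{T:hm}
Almost surely, the set of limit points of $\widehat q(y)$ as $y\to\infty$ is
\[
\Big[a,\ \frac12+\frac\gamma4\Big],\qquad\text{where}\quad a=\frac1{1+(2-\gamma^2/2)\,r_+}\in\Big(0,\ \frac12-\frac\gamma4\Big].
\]
\end{theorem}

Let $G_n$ be the finite map obtained from $G$ by wiring all vertices outside $[1,n]$ into one vertex $\partial$. Let $\phi$ be the Gaussian free field on $G_n$, with $\phi(\partial)=0$ and $\E(\phi(x)-\phi(y))^2=\R(x\lr y)$. Let $\tau_{\rm cov}$ be the time that simple random walk from $\partial$ needs to visit every vertex.

\begin{theorem}\label{T:cover}
As $n\to\infty$, in probability,
\[
\frac{\max_x\R(x\lr\partial)}{\log n}\to\frac{r_+}{2\pi\sigma},\qquad
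\frac{\max_x\phi(x)}{\log n}\to\frac{\mathfrak m}{\sqrt{2\pi\sigma}},\qquad
\frac{\tau_{\rm cov}}{n(\log n)^2}\to\frac{3\,\mathfrak m^2}{2\pi\sigma}.
\]
\end{theorem}

\subsection{Some consequences and comments}

\paragraph{When LQG gives the wrong answer.} If the cut-off at $\kappa$ is ignored, the formulas become $r_+=2/(2-\gamma)^2$, $a=\frac12-\frac\gamma4$ and $\mathfrak m=(1-\gamma^2/4)^{-1}$. It was suggested in \cite{BvE} that the extreme volume exponents of LQG should give the sharp values in the conjecture, and that heuristic leads to the interval $[\frac12-\frac\gamma4,\frac12+\frac\gamma4]$. Theorem \ref{T:hm} confirms the upper end for every $\gamma$. The lower end is correct exactly when $\kappa\ge2(Q-2)$, and this can fail.

\begin{theorem}\label{T:small}
There is $c>0$ such that $a\le\frac12-c/\log(1/\gamma)<\frac12-\frac\gamma4$ for all sufficiently small $\gamma$.
\end{theorem}

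\paragraph{Earlier work.} For $\ZZ^2$, the leading order of the maximum of the free field was found in \cite{BDG}, and that of the cover time in \cite{DPRZ}. For planar graphs of bounded degree, $n(\log n)^2$ is a lower bound on the order of the cover time \cite{JS}. We pass from the free field to the cover time by a theorem of Zhai \cite{Zhai}, which builds on \cite{DLP}. For mated-CRT maps, the invariance principle is due to Gwynne, Miller and Sheffield \cite{GMS21}, and resistances and Green functions were estimated up to constants in \cite{GMS19,GM,BG}. We know of no earlier sharp constant for the cover time of a random map in an LQG universality class. Local traps are known to affect extremes on percolation clusters \cite{Abe,SZ}. The cut-off in our formulas is of the same kind as for branching random walks with perturbed leaves \cite{BGh}.

\paragraph{Idea of the proof.} Zoom in on a vertex. As long as the discs around it contain many cells, each unit of logarithmic scale adds resistance $1/(2\pi\sigma)$, and the number of such scales is read off from circle averages of the LQG field. This has to hold at all vertices simultaneously, although the invariance principle comes with no rate. Sections \ref{S:dec}--\ref{S:bulk} achieve this by decoupling the scales. The resistance that remains when the mesh is reached has an exponential tail, and Section \ref{S:trap} identifies its rate with $\kappa$. Sections \ref{S:cover} and \ref{S:hm} combine the two contributions.

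\paragraph{What is not proved.} We do not compute $\sigma$ or $\kappa$, and we do not know whether $\kappa\ge2(Q-2)$ for some $\gamma$. We treat wired boundary conditions only. The conjecture of \cite{BvE} for the UIPT is not addressed. Holden's invariance principle \cite{Holden} makes tree-weighted maps a natural next case.

\section{Background and notation}

We write $\cE(f)$ for the sum over edges of the squared increments of $f$, and $\rho=2\pi\sigma\R$ for the normalised resistance. The potential of a unit current has energy equal to the resistance and changes by at most $1$ along each edge. In particular, wiring a vertex to its neighbours lowers its resistance to any set by at most $1$.

\paragraph{The embedding.} See \cite{BP,DMS} for background. Let $\hat h$ be a whole-plane GFF with average zero on $\partial\DD$. We write $h_r(z)$ for circle averages and $\mu_h$ for the $\gamma$-LQG measure. Call a field $h$ \textbf{admissible} if it equals $\hat h-\gamma\log|\cdot|$, except that its radial part outside $\DD$ is replaced by an independent continuous function. The $\gamma$-quantum cone in its circle average embedding is admissible. All quantitative estimates below are uniform over admissible fields.

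Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$. At \textbf{level} $L$ we parametrise $\eta$ by the \textbf{mass} $\mu=e^L\mu_h$, with $\eta(0)=0$. The \textbf{cell} of $x\in\ZZ$ is $\eta([x-1,x])$, and $z_x=\eta(x)$. For the cone, at any level, the adjacency graph of the cells has the law of $G$ \cite{DMS}. The edges at a cell are determined by the cells near it, and the cells that meet a connected set span a connected subgraph. We \textbf{locate} each edge at a common point of its two cells. In a resistance, a subset of $\C$ stands for the set of cells that meet it.

The curve $\eta$ is built from a second GFF $g$, defined modulo a fixed period \cite{MS}. Its law is invariant under translations, rotations and scalings. The excursions of $\eta$ in an open set are determined by $g$ on any neighbourhood of the closure of that set \cite[Section 2]{GMS19}.

The \textbf{reference model} at level $y$ consists of $\hat h$, $g$ and $\eta$ in $\DD$, with mass $e^y\mu_{\hat h}$. The level of a disc $B(z,r)\subset\DD$ is
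\[
Y(z,r)=L+\gamma h_r(z)+\gamma Q\log r .
\]
Its \textbf{normalised fields} are $h-h_r(z)$ and $g-g_r(z)$ restricted to the disc, and its \textbf{angle} is $g_r(z)$ modulo the period. The normalised fields are independent of the levels of this disc and of all discs in $\DD$ containing it. By the LQG coordinate change, the configuration in $B(z,r)$ is the reference model at level $Y(z,r)$, up to a deterministic shift of the field coming from $-\gamma\log|\cdot|$. On the regions that we use, the shift has bounded Cameron--Martin norm. So, by H\"older's inequality, the shifted and unshifted versions of a functional satisfy
\begin{equation}\label{CM}
\|F^{\rm shift}\|_p\le C\|F\|_{p'}\quad\text{and}\quad\|F\|_p\le C\|F^{\rm shift}\|_{p'},\qquad 0<p<p'.
\end{equation}

Throughout, $K$ is a compact subset of $\DD\setminus\{0\}$, and $j_0$ is an integer with $B(z,e^{10-j_0})\subset\DD\setminus\{0\}$ for all $z\in K$. Given a centre $z\in K\cup\{0\}$ we write $B_j=B(z,e^{-j})$ and $Y_j=Y(z,e^{-j})$. For $j\ge j_0$, $(Y_j)$ is a Gaussian random walk with step variance $\gamma^2$. Its drift is $-\gamma Q$ if $z\neq0$ and $-\gamma(Q-\gamma)$ if $z=0$. We say \textbf{with high probability} (w.h.p.) for probability at least $1-Ce^{-cL}$.

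\paragraph{Known results.} We use the following.
\begin{enumerate}[(F1)]
\item When $\eta$ is parametrised by area, it has stationary increments and $\PP(\diam\eta[0,t]>r)\le Ce^{-cr^2/t}$ \cite[Section 1.2]{HY}.
\item The $\mu_{\hat h}$-mass of a disc has all moments of order in $(-\infty,4/\gamma^2)$, and $\mu_h(\DD)$ has a positive moment \cite{RV,BP}. In the reference model, the probability that some piece of $\eta$ of mass at most $1$ meets a given compact subset of $\DD$ and has diameter at least $r$ is $O(e^{-cy})$, for fixed $r$ \cite[Section 2]{GMS19}.
\item For the cone, as $L\to\infty$, the conditional law of the embedded random walk converges in probability to that of Brownian motion modulo time change, uniformly over starting points in compact sets \cite[Section 3]{GMS21}.
\item For the cone, the sum of $\diam^2\times\deg$ over the cells that meet $K$ is at most $C_0\area(K)+o(1)$ with probability tending to one, where $C_0$ does not depend on $K$ \cite[Section 2]{GMS19}.
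\item For $\delta,T>0$ there is $\delta_1>0$ such that, w.h.p., for all $z,z'\in K$ and $i,j\ge j_0$, we have $|h_{e^{-j}}(z)|\le(2+\delta)j+\delta L$, and $|Y_i(z)-Y_j(z')|\le\delta L$ whenever $i,j\le TL$, $|i-j|\le\delta_1L$ and $|z-z'|\le10e^{-\min(i,j)}$. This follows from the Borell--TIS inequality and a union bound over a grid.
\item Let $\tilde h$ be an independent GFF and $\alpha^2+\beta^2<4$. Almost surely, every disc in $\DD\setminus\{0\}$ contains a set of Hausdorff dimension at least $2-(\alpha^2+\beta^2)/2$ at whose points, as $r\to0$,
\[
\frac{h_r(z)}{\log(1/r)}\to\alpha,\qquad\frac{\tilde h_r(z)}{\log(1/r)}\to\beta,\qquad\mu_h(B(z,r))=r^{\gamma(Q-\alpha)+o(1)} .
\]
These are the typical points of the chaos measure of $\alpha h+\beta\tilde h$; see \cite{HMP,RV}.
\item Let $H_1,\dots,H_k$ be subspaces of a Gaussian Hilbert space, and let $F_i\ge0$ be measurable with respect to $H_i$. If $\|\sum\xi_i\|^2\le p\sum\|\xi_i\|^2$ for all $\xi_i\in H_i$, then $\E\prod F_i\le\prod\|F_i\|_p$. If instead $\|\sum\xi_i\|^2\ge q\sum\|\xi_i\|^2$ with $q>0$, then $\E\prod F_i\ge\prod\|F_i\|_q$ \cite{CDP}.
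\end{enumerate}

\section{Decoupling}\label{S:dec}

\subsection{Phases}
The cells in a region are not a local function of the fields, because the places where $\eta$ is cut depend on the mass accumulated since time $0$. We first remove this dependence.

Let $U,U'$ be discs, squares or annuli with $\overline U\subset U'$ and $\overline{U'}\subset\DD$. For an admissible field we also require $0\notin\overline{U'}$. A \textbf{strand} is an excursion of $\eta$ in $U'$ that meets $\overline U$; there are finitely many. Its \textbf{core} is the part between its first and last visits to $\overline U$, and its \textbf{phase} is the starting time of the core modulo $1$. The \textbf{picture} in $U$ is the family of cores, parametrised by mass and cut into cells as the phases dictate. In the reference model the phases are, by definition, independent and uniform.

Each strand has a part before its core and a part after it. Choose a closed disc in the interior of each such part, by a rule that commutes with translations and scalings. No other part of $\eta$ visits this disc. Let $f_i\ge0$ be the copy on the $i$th disc of a fixed smooth bump function of unit Dirichlet norm. Given $\eta$, we have $h=h^\circ+\sum\xi_if_i$, where the $\xi_i$ are standard Gaussians independent of each other and of $h^\circ$. The mass of the $i$th disc is $M_i(\xi_i)$, where $M_i(\xi)=\int e^{\gamma\xi f_i}d\mu^\circ$, the integral is over the disc, and $\mu^\circ$ is the mass given by $h^\circ$.

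Call $(U,U')$ \textbf{$\eps$-regular} if each of these parts has mass at least $3$ outside its disc and $\sum_i1/M_i'(0)\le c_0\eps$, where $c_0$ is a small constant. \textbf{Regular} means $\frac12$-regular. This event depends only on $\eta$ and $h^\circ$ near $\overline{U'}\setminus U$, and its probability tends to one with the level. When it occurs, different cores use different and non-consecutive cells. The picture then determines the cells contained in $U$ and all the edges at them.

\begin{lemma}\label{L:phase}
Consider $k$ pairs $(U,U')$ with disjoint sets $U'$, and remove all their bumps to form $h^\circ$. Given $\eta$ and $h^\circ$, if all pairs are $\eps$-regular, the joint density of the phases lies between $(1-\eps)^k$ and $(1+\eps)^k$. The same holds in the reference model, for pairs inside the region that carries the independent phases.
\end{lemma}
\begin{proof}
Let $\varphi$ be the Gaussian density. The density of $M_i(\xi_i)$ at $M_i(\xi)$ is $\varphi(\xi)/M_i'(\xi)$. As $M_i'$ is log-convex, this density is unimodal. As $M_i'(\xi)\ge M_i'(0)e^{-C|\xi|}$, its maximum is at most $C/M_i'(0)$. So the density of $M_i(\xi_i)$ modulo $1$ is within $C/M_i'(0)$ of $1$.

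Every strand lies entirely at positive times or entirely at negative times. For each strand, keep the coefficient of its disc on the side of time $0$, and condition on the other. Order the strands by their distance in time from $0$. Each phase equals $\pm M_i(\xi_i)$ plus a function of the earlier coefficients, so the conditional densities multiply. In the reference model, order the strands along each outer core instead.
\end{proof}

Cores avoid the discs, and levels of circles that avoid the sets $U'$ are functions of $h^\circ$. The lemma therefore lets us replace the phases by independent uniform ones. Together with absolute continuity, it gives a \textbf{transfer principle}: an event about the picture in a fixed region has probability tending to one in the cone as $L\to\infty$ if and only if the same is true in the reference model as $y\to\infty$.

\subsection{Discs and annuli}
Below, $F_i\ge0$ is a function of the fields in a disc or annulus $\cA_i$ (including its level and angle, both taken at the outer circle) and possibly of independent uniform phases. Put $[F]=\sup_y\|F\|_{p_0}$, where the norm is taken in the reference model at level $y$, and $p_0$ is a large absolute constant.

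\begin{lemma}\label{L:dec}
\begin{enumerate}[(a)]
\item In the reference model, let $\cA_1,\dots,\cA_k$ be discs with disjoint closures in $\DD$. Then $\E\prod F_i\le C\prod[F_i]$, where $C$ depends on the discs but not on the level.
\item For an admissible field, let $\cA_1,\dots,\cA_k\subset B_{j_0-2}$ be annuli centred at $z\in K\cup\{0\}$. Suppose that each spans $M\ge1$ scales and that they are separated by at least one scale. Then $\E\prod F_i\le C_M^k\prod[F_i]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any function on $\cA_i$ extends to the plane with at most $C$ times its Dirichlet energy. By duality, test functions $\varrho_i$ of mean zero supported in the $\cA_i$ satisfy $\|\sum\varrho_i\|_{H^{-1}}^2\le p\sum\|\varrho_i\|_{H^{-1}}^2$ with $p$ absolute. So (F7) applies to the normalised fields, with exponent $p$. Take $p_0=2p$.

(a) Given the normalised fields, the circle averages of $\hat h$ and $g$ on the $k$ boundaries form a Gaussian vector. It is nondegenerate, because one may add a smooth function equal to $1$ on one disc and $0$ on the others. Its conditional mean $b$ is itself Gaussian. The conditional density of the angles and of the levels $y+s_i$ is therefore at most $Ce^{C|b|}\prod e^{-|s_i|}$. Integrate each $F_i$ over its angle and against $e^{-|s_i|}ds_i$. Then apply Cauchy--Schwarz to remove $e^{C|b|}$, followed by (F7) and Minkowski's inequality.

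(b) The radial increments of $g$ across the gaps are independent Gaussians of variance at least one. So we may replace the angles by independent uniform variables at cost $C^k$. Condition on the radial parts of both fields about $z$, and apply (F7) to the lateral parts. This gives the bound $\E\prod_i\E[F_i^p\mid\text{radial parts}]^{1/p}$. The $i$th factor depends only on the level of $\cA_i$ and the radial increments within $\cA_i$. Integrate the factors out, innermost first, using the Markov property, Jensen's inequality and \eqref{CM}.
\end{proof}

\section{A bound on resistances at all scales}

For a compact set $S$ and $r>0$, let
\[
X(S,r)=\sup\sum_J\min\big(1,\diam\eta(J)/r\big)^2 .
\]
The supremum is over families of non-overlapping time intervals $J$ such that $\eta(J)$ meets $S$, and either $J$ has length $1$ or $\diam\eta(J)\ge r$. We may trim the long pieces to diameter $r$. So $X(S,r)$ depends only on the fields within distance $2r$ of $S$, and it does not involve phases.

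\begin{proposition}\label{P:X}
If the $3r$-neighbourhood of $S$ lies in $\DD$, then in the reference model $\sup_y\E e^{\lambda X(S,r)}<\infty$ for every $\lambda>0$.
\end{proposition}
\begin{proof}
\emph{Small $\lambda$.} Let $\Theta(w)$ be the supremum of $\diam^2/\area$ over the allowed (trimmed) pieces that contain $w$. Then $X(S,r)\le r^{-2}\int\Theta(w)\,dw$, where the integral is over the $r$-neighbourhood of $S$. By Jensen's inequality it suffices to bound $\E e^{c\Theta(w)}$ uniformly in $w$ and $y$.

Run $\eta$ forwards and backwards from $w$ until it leaves $B(w,e^{-j})$. Let $\Theta_j$ be $e^{-2j}$ divided by the smaller of the two areas filled. It is independent of $\hat h$ and has a uniform exponential tail, by (F1). A piece through $w$ with diameter in $(2e^{-j},2e^{1-j}]$ has $\diam^2/\area\le C\Theta_j$. Apart from boundedly many top scales, such a piece can be allowed only if it has mass $1$. Given $Y(w,e^{4-j})\in[k,k+1]$, a piece of mass $1$ and of this diameter exists with probability at most $Ce^{-c|k|}$, by (F2). Cauchy--Schwarz gives
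\[
\E e^{c\Theta(w)}\le C+C\sum_{k\in\ZZ}e^{-c|k|}\sum_j\PP\big(Y(w,e^{4-j})\in[k,k+1]\big).
\]
The inner sum is bounded, since the level is a random walk with nonzero drift.

\emph{All $\lambda$.} Cover the $r$-neighbourhood of $S$ by grid squares $S_i$ of side $r/M$. A piece of diameter $d\ge r/M$ meets at least $cM\min(1,d/r)$ of them. A smaller piece has $M^2$ times more weight in $X(S_i,r/M)$ than in $X(S,r)$. Hence
\[
X(S,r)\le\frac CM\sum_iX(S_i,r/M).
\]
Split the squares into a number of classes that does not depend on $M$, so that within each class the concentric discs of radius $10r/M$ have disjoint closures. Apply H\"older's inequality over the classes and Lemma \ref{L:dec}(a) within each. What remains is an exponential moment of order $C\lambda/M$ for one fixed square. For large $M$ this is bounded, by the first step.
\end{proof}

Given the centre $z$, put $X_k=X(\overline B_k\setminus B_{k+2},e^{-k-4})$. Lemma \ref{L:dec}(b), applied to each residue class modulo $5$, gives for all $\lambda>0$ and all finite sets $\mathcal S$ of scales $k\ge j_0-1$
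\begin{equation}\label{sumX}
\E\exp\Big(\lambda\sum_{k\in\mathcal S}X_k\Big)\le C_\lambda^{|\mathcal S|}.
\end{equation}

The next two lemmas are deterministic. The oscillation of a function on a curve means its oscillation over the cells that meet the curve.

\begin{lemma}\label{L:osc}
Let $f$ change by at most $1$ along each edge. Let $\Gamma$ be a random curve in $S$ that meets any set of diameter $d$ with probability at most $Cd/r$. Then the mean oscillation of $f$ on $\Gamma$ is at most $C'(X+\sqrt{X\cE'})$. Here $X=X(S,r)$, and $\cE'$ is the energy of $f$ on the edges located within distance $r$ of $S$.
\end{lemma}
\begin{proof}
Let $w_x$ be the largest absolute increment of $f$ along an edge at $x$. The cells that meet $\Gamma$ span a connected graph, so the oscillation is at most the sum of $w_x$ over these cells. Cells of diameter at least $r$ contribute at most $X$. For the others, take expectations and use Cauchy--Schwarz.
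\end{proof}

\begin{lemma}\label{L:chain}
Let $i\le a_1<b_1\le\dots\le a_s<b_s\le j$, where $s=0$ is allowed, and put $R_*=\sum_u\R(B_{b_u}\lr B_{a_u}^c)$. Let $\mathcal S$ be the set of $k\in[i-1,j+1]$ that lie in none of the intervals $(a_u,b_u-1)$, and put $X_*=\sum_{k\in\mathcal S}X_k$. Then
\[
\sqrt{R_*}\le\sqrt{\R(B_j\lr B_i^c)}\le\sqrt{R_*}+C\sqrt{X_*}.
\]
If the cell of $x$ meets $B_{j+2}$, then
\[
\sqrt{\R(x\lr B_i^c)}\le\sqrt{R_*+\R(x\lr B_{j+1}^c)}+C\sqrt{X_*}.
\]
\end{lemma}
\begin{proof}
The resistance across an annulus involves only edges located in it, so the lower bound is the series law.

Let $f$ be the potential of the unit current from $x$ to $B_i^c$, and let $R$ be its energy. For each $k\in\mathcal S$, Lemma \ref{L:osc} provides a circle $\Gamma_k$ about $z$ with radius in $(e^{-k-1},e^{-k})$, and a radial segment crossing $\overline B_k\setminus B_{k+2}$, on each of which $f$ oscillates by at most $C(X_k+\sqrt{X_k\cE_k})$. Here the local energies satisfy $\sum\cE_k\le CR$. The segment joins $\Gamma_k$ to $\Gamma_{k+1}$.

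By Dirichlet's principle applied to a truncation of $f$, the drop from the minimum on $\Gamma_{b_u-1}$ to the maximum on $\Gamma_{a_u}$ is at most $(\R(B_{b_u}\lr B_{a_u}^c)\,\cE'_u)^{1/2}$, where $\cE'_u$ is the energy in that annulus. The drop from $x$ to the maximum on $\Gamma_{j+1}$ is bounded in the same way, with $\R(x\lr B_{j+1}^c)$ and the energy in $B_{j+1}$. Finally, $f$ vanishes on $\Gamma_{i-1}$. Summing and using Cauchy--Schwarz,
\[
R\le\sqrt R\,\Big(\sqrt{R_*+\R(x\lr B_{j+1}^c)}+C\sqrt{X_*}\Big)+CX_*,
\]
which gives the last claim. For the source $B_j$ the proof is the same, without the innermost term.
\end{proof}

\section{The conductivity}

The invariance principle (F3) does not see the normalisation of the Dirichlet energy. We obtain it by a superadditive argument in the manner of \cite{DM}.

\begin{proposition}\label{P:sigma}
There is $\sigma\in(0,\infty)$ such that, for $0<r_1<r_2<1$, in the cone and in the reference model,
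\[
\R\big(B(0,r_1)\lr B(0,r_2)^c\big)\to\frac{\log(r_2/r_1)}{2\pi\sigma}
\]
in probability as the level tends to infinity.
\end{proposition}
\begin{proof}
For an open square $S$ of area $|S|$, let $\cE_S$ be the energy on edges both of whose cells lie in $S$. Let $V(S)$ be the set of cells that lie in $S$ together with all their neighbours. For $v\in\RR^2$ put $f_v(x)=v\cdot z_x$ and
\[
e(S,v)=\min\{\cE_S(f_v+f):f\text{ supported in }V(S)\}.
\]
Fix $v$, and let $F(S)$ be either $\cE_S(f_v)$ or $\cE_S(f_v)-e(S,v)$. In both cases $F$ is nonnegative and superadditive over disjoint subsquares. By (F4) and the transfer principle, $F(S)\le C_1|S|$ with probability tending to one. Put $\bar F(S)=\min(F(S)/|S|,C_1)$.

Let $S_0=(-\frac1{10},\frac1{10})^2$, and use the reference model with the pair $(3S_0,4S_0)$. Attach to each dyadic subsquare $S$ the pair $(3S,4S)$ and the concentric disc of radius five times its side. These discs are nested, so along any chain of subsquares their levels form a Gaussian random walk with negative drift. Let $\Phi(y)$ be the mean of $\bar F(S_0)$ at level $y$. Changing $y$ is a Cameron--Martin shift on $4S_0$, so $\Phi$ is uniformly continuous.

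\emph{Step 1: $\Phi$ converges.} Given $y>y_0$, subdivide each square until its level first falls below $y_0$. Superadditivity and Lemma \ref{L:phase} give
\[
\Phi(y)\ge\E\,\Phi(Y_\tau)-o(1)\qquad(y_0\to\infty),
\]
uniformly in $y$. Here $Y_\tau$ is the first value below $y_0$ of the walk started at $y$. The overshoot $y_0-Y_\tau$ is tight, and it is less than $\delta$ with probability at least some $c(\delta)>0$. Take $y_0$ along a sequence realising $\limsup\Phi$, and $y$ along one realising $\liminf\Phi$. We find that these two numbers differ by at most the modulus of continuity of $\Phi$ at $\delta$. So $\Phi$ has a limit $\Phi_\infty$.

\emph{Step 2: $\bar F(S_0)$ concentrates.} Let $W_k$ be the average of $\bar F$ over the $4^k$ subsquares of generation $k$. Then $W_k\le\bar F(S_0)$, and $\E W_k\to\Phi_\infty$ as $y\to\infty$. Consider two of these squares at distance at least $d$. Given the fields outside the two discs of radius $d/3$ around them, the fields inside are independent. As $k\to\infty$, their harmonic parts become constant on the scale of the squares. So the two pairs of normalised fields and angles, given the two levels, approach independent copies of the reference law in total variation. The phases decouple by Lemma \ref{L:phase}. Hence $\limsup_y\operatorname{Var}W_k\to0$ as $k\to\infty$, and $\bar F(S_0)\to\Phi_\infty$ in probability.

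Thus the quadratic form $e(S,v)/|S|$ has a deterministic limit. It is invariant under rotation by $\pi/2$, so it equals $\sigma|v|^2$ for some $\sigma\in[0,\infty)$. By transfer, the same holds for all small squares in the cone away from $0$.

\emph{Step 3: annuli.} Work in the cone. Let $u_L$ and $u$ be the discrete and continuum voltages across the annulus, with boundary values $1$ and $0$. We show that $\cE(u_L)\to\sigma\int|\nabla u|^2$. Tile the annulus by squares of side $\delta$.

For the upper bound, take a smooth $\tilde u$ with these boundary values, constant near each boundary circle, whose energy is close to that of $u$. In each square, add to $\tilde u(z_x)$ the minimising $f$ for the gradient of $\tilde u$ at the centre. By (F4), the edges near the grid lines contribute $o(1)$, and the total energy is at most $\sigma\int|\nabla\tilde u|^2+O(\delta)+o(1)$.

For the lower bound, (F3) gives $u_L(x)-u(z_x)\to0$ uniformly. Let $S$ be a square inside the annulus, and let $\ell$ be the tangent affine function of $u$ at its centre, so that $|u_L-\ell|\le C\delta^2$ on $S$ for large $L$. Let $\zeta$ be a cut-off function compactly supported in $S$, with gradient at most $CM/\delta$, and equal to $1$ outside a set of area $|S|/M$. The increment of $\ell+\zeta(u_L-\ell)$ along an edge $xx'$ is a convex combination of those of $u_L$ and $\ell$, up to an error $CM\delta|z_x-z_{x'}|$. By (F4),
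\[
e(S,\nabla\ell)^{1/2}\le\big(\cE_S(u_L)+C|S|/M\big)^{1/2}+CM\delta|S|^{1/2}.
\]
Square, sum over $S$, and let $L\to\infty$, then $\delta\to0$, then $M\to\infty$.

Finally $\sigma>0$, since the resistance is tight by Lemma \ref{L:chain} and \eqref{sumX}.
\end{proof}

\section{Resistance across fine scales}\label{S:bulk}

Call a scale $j$ \textbf{fine} if $Y_j\ge\sqrt L$, and \textbf{regular} if the pair $(B_{j+1},B(z,e^{-j}/2))$ is regular.

\begin{proposition}\label{P:bulk}
Given $A,T,\delta>0$ there is $\delta'>0$ with the following property. For each $z\in K\cup\{0\}$, with probability $1-O(e^{-AL})$ uniformly in $z$, we have for all $j_0\le i<j\le TL$:
\begin{enumerate}[(i)]
\item $X_j\le\delta L$.
\item If at most $\delta'L$ scales in $[i,j]$ are not fine, then $|\rho(B_j\lr B_i^c)-(j-i)|\le\delta L$. Moreover, every $x$ whose cell meets $B_{j+2}$ satisfies
\[
\rho(x\lr B_i^c)\le j-i+(1+\delta)\,\rho(x\lr B_{j+1}^c)+\delta L .
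\]
\item If $z\ne0$, $j-i\ge\delta L$ and all scales in $[i,j]$ are fine, then one of them is regular.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\eps>0$. Apply \eqref{sumX} with $\lambda$ large, and take a union bound over the at most $2^{TL+3}$ sets of scales. This gives $\eps'>0$ such that, with the required probability,
\begin{equation}\label{fewX}
\sum_{k\in\mathcal S}X_k\le\eps L\quad\text{for all $\mathcal S\subset[j_0-1,TL+1]$ with }|\mathcal S|\le\eps'L .
\end{equation}
In particular (i) holds.

Group the scales into blocks of length $M$. In each block take nested annuli $\cA\subset U\subset U'$ with integer scales, omitting at most four scales at either end. Call the block \emph{good} if $(U,U')$ is regular, all cells meeting $\cA$ lie in $U$, and the normalised resistance across $\cA$ is within $1$ of the number of scales it spans. Call it \emph{bad} if its outer scale is fine but it is not good.

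In the reference model, a block is good with probability tending to one with the level, by Proposition \ref{P:sigma} and (F2). Lemma \ref{L:dec}(b) bounds the probability that $k$ given blocks are all bad and irregular. Lemmas \ref{L:phase} and \ref{L:dec}(b) bound the probability that they are all bad and regular. Both bounds have the form $\theta_L^k$, where $\theta_L\to0$ as $L\to\infty$. So for any fixed $M$ and $\delta'$, there are at most $\delta'L$ bad blocks, with the required probability. The same argument, applied to every fifth scale, proves (iii).

Apply Lemma \ref{L:chain} to the good blocks within $[i,j]$. Under the hypothesis of (ii), we have $|\mathcal S|\le CTL/M+CM\delta'L$ and $|2\pi\sigma R_*-(j-i)|\le CTL/M+CM\delta'L$ for large $L$. Choose $\eps$ small in terms of $\delta$ and $T$, then $M$ large, then $\delta'$ small. Now (ii) follows from \eqref{fewX}.
\end{proof}

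We will always take $A>2T$. The proposition then holds w.h.p.\ simultaneously for all centres in $K$ that belong to the grids $e^{-k}\ZZ^2$, $k\le TL+5$.

\section{The trap exponent}\label{S:trap}

\subsection{Bubbles}
For an integer interval $I=[i,j]$, let $\ell(I)$ be the largest coordinate of $Z_{i-1}-\min Z$ and $Z_j-\min Z$, where the minimum is over $[i-1,j]$. The \textbf{displacement} of $I$ is $Z_j-Z_{i-1}$. Say that $I$ is \textbf{$\eps$-flat} if, in both coordinates, this minimum is at least $\min(Z_{i-1},Z_j)-\eps$. Let $\partial I$ be the set of vertices of $I$ with a neighbour outside $I$. These are the vertices at which a coordinate of $m$ attains a new minimum when $I$ is read from one of its ends. So $\partial I$ and $\R(x\lr\partial I)$ depend only on the increments of $Z$ over $I$.

The bubbles around a vertex are totally ordered by inclusion. A \textbf{neck} is a bubble $[i,j]$ such that $[i+1,j-1]$ is also a bubble; it is around $0$ if the latter is. Exactly four edges join $\{i,j\}$ to $[i+1,j-1]$. In the chain of necks around $0$, the resistance from $0$ to the endpoints therefore grows by at least $1/4$ every two steps. Hence
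\begin{equation}\label{necks}
\E\,\#\{\text{necks $I$ around $0$ with }\R(0\lr\partial I)\ge t\}\le10\sum_{k\ge0}\mathsf p(t+k).
\end{equation}

Long bubbles are rare. If $[i,j]$ is a bubble of length $N$, then up to the oscillations of $Z$ in the two end cells, three things happen. The first third of the path stays in a quadrant, the reversed last third does too, and the total displacement is bounded. The first two events each have probability $O(N^{-2/\gamma^2})$ \cite{Shimura}. Given them, the last has probability $O(1/N)$. The constants are polynomial in the two oscillations, which have Gaussian tails. Summing over intervals,
\begin{equation}\label{long}
\PP(\text{some bubble around $0$ is longer than }V)\le CV^{1-4/\gamma^2}.
\end{equation}

\begin{lemma}\label{L:steer}
Let $\ell\ge1$, and condition on the increments of $Z$ over an interval $I$ with $\ell(I)\le\ell$. Let $I^+$ be $I$ extended by $\lceil\ell\rceil+2$ vertices on each side.
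\begin{enumerate}[(a)]
\item With probability at least $e^{-C\ell}$, $I^+$ is a neck and $\ell(I^+)\le2$.
\item For $\eps\le1$, the law of the displacement of $I^+$, restricted to the event that $I^+$ is $\eps$-flat, has density at least $c(\eps)e^{-C\ell}$ on $[-1/\eps,1/\eps]^2$. Here $C$ does not depend on $\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Brownian motion follows a path of bounded speed for time $O(\ell)$, to within a fixed distance, with probability at least $e^{-C\ell}$. For (a), go outwards from each end of $I$. Move to the coordinatewise minimum over $I$ in time $\lceil\ell\rceil$, and then down by $10$ in both coordinates in each of the last two steps, all to within distance $1$. For (b), let the left piece climb by $3\ell+3/\eps$ in both coordinates without falling by $\eps$. Let the right piece descend to the prescribed endpoint, using the same lower bound for the killed transition density.
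\end{proof}

\begin{proposition}\label{P:kappa}
The limit $\kappa_0=-\lim t^{-1}\log\mathsf p(t)$ exists in $(0,\infty)$. For every $\delta>0$ there is $C$ such that, for all large $t$, some interval $I\ni0$ of length at most $Ct$ satisfies
\[
\PP\big(I\text{ is a bubble},\ \ell(I)\le C,\ \R(0\lr\partial I)\ge t\big)\ge e^{-(\kappa_0+\delta)t}.
\]
\end{proposition}
\begin{proof}
Define $\kappa_0$ as the lower limit. Iterating Lemma \ref{L:steer}(a) shows that it is finite.

To see that it is positive, use the cone at level $L$ with centre $0$. By \eqref{long} and (F2), w.h.p.\ the cells of all bubbles around $0$ lie in $B_{j_0}$. For $T$ large, w.h.p.\ $B_{TL}$ has mass less than $1$, so the cell of $0$ leaves it. Lemma \ref{L:chain} with $s=0$ and \eqref{sumX} then give $\R(0\lr B_{j_0}^c)<CL$ w.h.p. Thus $\mathsf p(CL)\le Ce^{-cL}$.

It remains to concatenate bubbles. Call a vertex $x$ \emph{nice} if all coordinates of $Z_{x-1}-m_x$ and $Z_x-m_x$ lie in $[\eps,1/\eps]$. Fix $\delta\in(0,1)$. Choose $A$ large and $\eps$ small so that, for large $t$, the following hold outside an event of probability $e^{-(\kappa_0+2)t}$:
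\begin{itemize}
\item no bubble around $0$ is longer than $V=e^{At}$;
\item $Z$ oscillates by at most $\delta t$ in every cell of $[-V,V]$;
\item some vertex in $[0,\delta t]$ is nice.
\end{itemize}
Let $\mathcal T$ be the event that $0$ is nice and lies inside a bubble $I$ of length at most $V$, whose end cells have oscillation at most $\delta t$, and with $\R(0\lr\partial I)\ge(1-\delta)t$. Such a bubble has $\ell(I)\le2\delta t$. Fix a large $t$ with $\mathsf p(t)\ge e^{-(\kappa_0+\delta)t}$. Shifting the nice vertex to the origin gives $\PP(\mathcal T)\ge e^{-(\kappa_0+2\delta)t}$.

On $\mathcal T$ let $I_1$ be the smallest such bubble. Suppose that we have found a bubble $I_k$ with $\ell(I_k)\le2\delta t$, without looking at the increments outside it. Let $J=I_k^+$, with $\ell=2\delta t$. Form $Z'$ by replacing the path over $J$ with an independent Brownian bridge of duration one and the same displacement, and call the new vertex $0$. Declare success if $J$ is $\eps$-flat and $Z'\in\mathcal T$. By Lemma \ref{L:steer}(b), success has conditional probability at least $c(\eps)e^{-C\delta t}\PP(\mathcal T)$. On success, take the smallest bubble witnessing $\mathcal T$ for $Z'$, and let $I_{k+1}$ be the corresponding interval for $Z$. It too is found without looking outside it.

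On success, the minimum of $Z$ over $J$ is at least $m'_0$ in both coordinates. So $I_{k+1}$ is a bubble. Also, $G$ with $J$ wired differs from the map $G'$ of $Z'$ only in edges with both ends in the set formed by $0$ and its $G'$-neighbours. Wiring that set costs at most $1$, so the series law gives
\[
\R(0\lr\partial I_{k+1})\ge\R(0\lr\partial I_k)+(1-\delta)t-1 .
\]
Thus for every $k$, with probability at least $(c(\eps)e^{-(\kappa_0+C\delta)t})^k$, there is a bubble around $0$ with length at most $k(V+Ct)$, with $\ell\le2\delta t$, and with resistance at least $k((1-\delta)t-1)$. Since $t$ is fixed, there are only $O(k^2)$ possible intervals. As $\delta$ can be taken small and then $t$ large, both claims follow.
\end{proof}

\subsection{Traps inside a disc}
For a centre $z$ and a scale $j$, let $N_t$ be the number of cells $x$ contained in $B_{j+1}$ with $\R(x\lr B_{j+1}^c)\ge t$, multiplied by the indicator that $j$ is regular. The next result shows that bubbles are essentially the cheapest traps, and that traps decouple from the larger scales.

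\begin{proposition}\label{P:trap}
For $\kappa'<\kappa_0$ there is $C$ such that, for $z\in K$, $j\ge j_0$ and $y,t\ge0$,
\[
\E\big[N_t;\,Y_j\in[y,y+1]\big]\le Ce^{Cy-\kappa't}\sup_{[y,y+1]}(\text{density of }Y_j).
\]
\end{proposition}
\begin{proof}
Let $F$ be the average of $N_t$, in the reference model, over the phases, the angle and the level in $[y,y+1]$. It is a function of the normalised fields. By Lemma \ref{L:phase} and \eqref{CM}, it suffices to prove that $\|F\|_p\le Ce^{Cy-\kappa't}$ for some $p>1$. Since $N_t$ is at most the mass of the disc, $\|F\|_{p_1}\le Ce^y$ for a fixed $p_1\in(1,4/\gamma^2)$. By interpolation and \eqref{CM}, it is enough to prove, for every $\kappa''<\kappa_0$ and $q<1$, that
\begin{equation}\label{goal}
\|F^{\rm shift}\|_q\le Ce^{Cy-\kappa''t},
\end{equation}
for one particular shift of bounded norm.

Work in the cone at level $0$. Take a small disc $D=B(w,r_1)$ near $0$, with $0\notin4D$, and a constant $k_0$. Let $E$ be the event that:
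\begin{itemize}
\item exactly two excursions of $\eta$ in $B(0,\frac12)\setminus\overline{2D}$ join its two boundary circles, and the inward one passes through $0$;
\item the mass of $B(0,\frac12)\setminus D$, the number of crossings of $2D\setminus D$ by $\eta$, and $|h_{r_1/2}(w)|$ are all at most $k_0$.
\end{itemize}
This event is determined by the fields outside $\frac12D$. For $w$ near $0$, with positive probability $\eta$ visits $w$ exactly once, after time $0$ and before it next leaves $B(0,\frac12)$. By continuity of $\eta$, $\PP(E)>0$ if $r_1$ is small and $k_0$ is large.

Consider $N_t$ for the disc $B(w,r)$, where $r=r_2e^{-y}$ and $r_2$ is much smaller than $r_1$. The radial increments of the fields between radii $r_1/2$ and $r$ are independent of $E$ and of the normalised fields in $B(w,r)$. So on $E$, the level and angle of $B(w,r)$ have conditional density at least $ce^{-Cy}$ at levels in $[y,y+1]$. The normalised fields have maximal correlation at most $2r/r_1$ with the fields outside $\frac12D$, as one sees from their Fourier modes. For $r_2$ small, Lemma \ref{L:phase} and the reverse inequality in (F7) give
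\begin{equation}\label{rev}
\E[N_t\one_E]\ge ce^{-Cy}\,\E[F^{\rm shift}\one_E]\ge ce^{-Cy}\|F^{\rm shift}\|_q .
\end{equation}

We now bound the left side from above. Let $b$ be the last vertex whose cell meets $\overline{2D}$, and put $I=[1,b]$. On $E$, all cells that meet $\overline{2D}$ belong to $I$, and all cells of $I$ other than $b$ lie in $B(0,\frac12)$. A cell in $\partial I$ is not contained in $2D$. Unless it is $b$, it either avoids $D$ or contains a crossing of $2D\setminus D$. So $|\partial I|\le2k_0+1$, and $\ell(I)$ is at most $2k_0+1$ times the largest oscillation of $Z$ in a cell of $I$. Also
\[
N_t\le\#\{x\in I:\R(x\lr\partial I)\ge t\}\le b\le1+k_0+\mu(D).
\]
The last variable has a moment of order $p_1$. Fix $\delta>0$. For $A$ large, the event $\{b>e^{At}\}$ contributes $O(e^{-\kappa_0t})$ to $\E[N_t\one_E]$. So does the event that $Z$ oscillates by more than $\delta t/(2k_0+1)$ in a cell of $[1,e^{At}]$. Sum over the values of $b$ and $x$, and shift $x$ to the origin. By stationarity the remaining contribution is at most
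\[
\sum_{I\ni0}\PP\big(\ell(I)\le\delta t,\ \R(0\lr\partial I)\ge t\big).
\]
The map $I\mapsto I^+$ is injective. So for $t\ge1/\delta$, Lemma \ref{L:steer}(a) and \eqref{necks} bound this sum by $Ce^{C\delta t}\sum_k\mathsf p(t+k)$. With Proposition \ref{P:kappa} and \eqref{rev}, and $\delta$ small, this proves \eqref{goal} for large $t$. For bounded $t$ it follows from the bound on $\|F\|_{p_1}$.
\end{proof}

\section{Proof of Theorem \ref{T:cover}}\label{S:cover}

\subsection{Upper bounds}
Fix any radius $r\le e^{-j_0-2}$, and write $\rho(x)=\rho(x\lr B(z_x,r)^c)$.

\begin{proposition}\label{P:upper}
Let $0<\lambda<\min\{\kappa,(Q^2-4)/2\}$ and $\eps>0$. With high probability,
\[
\sum_{x:z_x\in K}e^{\lambda\rho(x)}\le e^{(\psi(\lambda)+\eps)L},\qquad
\min_{x:z_x\in K}\rho(x)\ge(r_--\eps)L,\qquad
\Big|\rho(0)-\frac{L}{2-\gamma^2/2}\Big|\le\eps L .
\]
With probability tending to one, if $K$ has nonempty interior, the minimum is at most $(r_-+\eps)L$.
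\end{proposition}
\begin{proof}
Fix $\kappa'\in(2\pi\sigma\lambda,\kappa_0)$, let $T=2/(\gamma(Q-2))$, and let $\delta$ be small. Take $\delta_1\le\delta$ from (F5). Work on the event of (F5) and of Proposition \ref{P:bulk} with parameter $\delta_1$, for all grid centres in a small neighbourhood of $K$.

Given $x$, let $\tau$ be the first scale with $Y_\tau(z_x)\le2\delta L$. By (F5), $(r_--C\delta)L\le\tau\le TL$. Let $z$ be the point of $e^{-\tau-5}\ZZ^2$ nearest to $z_x$. For the centre $z$, all scales below $\tau$ have level at least $\delta L$, and those within $\delta_1L+2$ of $\tau$ have level at most $4\delta L$. Proposition \ref{P:bulk} gives a regular scale $j<\tau$ among the latter, and
\[
j-2\delta L\le\rho(x)\le j+(1+\delta)\,\rho(x\lr B_{j+1}^c)+\delta L .
\]
The left inequality proves the lower bound on the minimum.

At most $X_j\le L$ cells meet both $B_{j+2}$ and $B_{j+1}^c$. Put $\lambda'=2\pi\sigma(1+\delta)\lambda$, which is less than $\kappa'$. On our event,
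\[
\sum_xe^{\lambda\rho(x)}\le e^{C\delta L}\sum_{cL\le j\le TL}\ \sum_z e^{\lambda j}\,\one_{\{0\le Y_j(z)\le4\delta L\}}\Big(L+\sum_{t\ge0}e^{\lambda'(t+1)}N_t\Big),
\]
where for each $j$ the centre $z$ runs over at most $e^{2j+C\delta L}$ deterministic points. On $[0,4\delta L+1]$, the density of $Y_j$ is at most $\exp(-(Qj-L/\gamma)^2/(2j)+C\delta L)$. By Proposition \ref{P:trap}, the mean of the right side is at most
\[
e^{C\delta L}\sup_{j>0}\exp\Big((2+\lambda)j-\frac{(Qj-L/\gamma)^2}{2j}\Big)=e^{(\psi(\lambda)+C\delta)L}.
\]
Markov's inequality gives the first claim.

For the root, put $s=L/(\gamma(Q-\gamma))=L/(2-\gamma^2/2)$. For any $\delta''>0$, w.h.p.\ all scales up to $(1-\delta'')s$ are fine. Also, w.h.p.\ $B_j$ has mass less than $1$ for $j=\lceil(1+\delta'')s\rceil$, so that $\rho(0\lr B_{j+1}^c)=0$. Apply Proposition \ref{P:bulk}(ii), with $\delta''$ small in terms of $\delta'$.

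For the last claim, take $\alpha$ close to $-2$ and a point in the interior of $K$ as in (F6). Repeat the argument for the root with $s=L/(\gamma(Q-\alpha))$, for the cell that contains this point and a nearby grid centre. The levels at that centre are controlled by (F5).
\end{proof}

To place $G_n$ in the cone, fix a small $t_0>0$ and a much smaller $t_1$. Put $L=\log(n/t_1)$, and use the $n$ vertices that follow $\lfloor e^Lt_0\rfloor$. By stationarity, wiring their complement gives a copy of $G_n$; we relabel them as $[1,n]$. Their cells fill, up to $o(1)$, the part of $\eta$ between $\mu_h$-times $t_0$ and $t_0+t_1$. We can choose $t_0$, then $K$ and $r$, then $t_1$, so that with probability as close to one as we like, this set lies in $K$ and has diameter less than $r$. On that event,
\begin{equation}\label{place}
\rho(x\lr\partial)\le\rho(x)\qquad\text{for all }x\in[1,n].
\end{equation}
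Letting $\lambda\uparrow\lambda_1$ in Proposition \ref{P:upper} gives the upper bound on the resistance in Theorem \ref{T:cover}.

Let $M_n=\sqrt{2\pi\sigma}\,\E[\max\phi\mid G_n]$. By Jensen's inequality,
\[
M_n\le\frac1{\sqrt{2\lambda}}\log\sum_xe^{\lambda\rho(x\lr\partial)}.
\]
Letting $\lambda\uparrow\lambda_2$ gives $M_n\le(\mathfrak m+o(1))\log n$ in probability.

\subsection{Lower bounds}
We must find traps at thick points of the field. To make the two independent, we take the thick points from one map and the traps from a resampled copy.

Fix $\alpha^2+\beta^2<4$ and a small $\delta$. Put $d=2-(\alpha^2+\beta^2)/2$ and $s=\lfloor(1-2\delta)L/(\gamma(Q-\alpha))\rfloor$. Let $t$ be a constant multiple of $s$, to be chosen later.

\paragraph{Slots.} Let $I$ be the interval that Proposition \ref{P:kappa} provides for the resistance $t/(2\pi\sigma)$. Let $J=I^+$, which has length $O(L)$. Fix a large integer $k$. For $1\le u\le k$, the $u$th \emph{rung} is the pair of vertices at distance $u$ to the left and right of $J$. Place disjoint translates of $J$, with its rungs, consecutively along $[1,n]$. Call a translate a \textbf{slot} if:
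\begin{itemize}
\item $J$ is $1$-flat, with displacement in $[-1,1]^2$;
\item in both coordinates, the minima of the two cells of the first rung lie more than $1$ below both endpoints of the path over $J$;
\item every rung bounds a bubble.
\end{itemize}
Given the first two conditions, the third does not depend on the path inside $J$, and neither do the edges between vertices outside $J$. Translates are slots independently, with probability at least $c(k)L^{-C}$. So w.h.p.\ every subinterval of $[1,n]$ of length $e^{\delta L/3}$ contains a slot.

Start from a Brownian motion $Z'$ with map $G_n'$, embedded in the cone as above. Obtain $Z$ by resampling the path over $J$ in every slot, independently, given its displacement and its flatness. Then $Z$ is again a Brownian motion; let $G_n$ be its map. Call a slot a \textbf{trap} if, in $G_n$, the vertex corresponding to $0\in I$ has normalised resistance at least $t$ to the translate of $\partial I$. By Proposition \ref{P:kappa} and Lemma \ref{L:steer}(b), given $Z'$ and its embedding, slots are traps independently, each with probability at least $e^{-(\kappa+C\delta)t}$.

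Seen from outside, a slot is a single conductance, of size at least $2$, between the vertices of its last rung. This conductance depends on the inside of $J$ only up to $C/\sqrt k$. Indeed, delete $J$ and impose a unit voltage across the last rung. The energy is bounded, so some rung carries a voltage of at most $C/\sqrt k$. Making the potential constant on that rung and inside it costs at most $C/\sqrt k$. For large $k$, resistances between sets of last rungs and $\partial$ therefore agree in $G_n$ and $G_n'$ up to a factor $1+\delta$.

\paragraph{Thick points.} With probability close to one, the cells of $[1,n]$ in $G_n'$ cover a fixed neighbourhood of one of finitely many fixed discs $O\subset K$. Let $\mathcal Z$ be the set of $z\in O\cap10e^{-s}\ZZ^2$ with $Y_j(z)\ge\delta L$ for all $j_0\le j\le s$. Let $\tilde h$ be an independent GFF. The set in (F6) is a countable union of sets on which the first two limits hold uniformly up to a small tolerance, and one of these has dimension greater than $d-\delta$. Using (F5) to move to grid points, we get that with probability tending to one
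\begin{equation}\label{thick}
\#\{z\in\mathcal Z:\tilde h_{e^{-s}}(z)\ge(\beta-\delta)s\}\ge e^{(d-\delta)s}.
\end{equation}

By the negative moments in (F2), w.h.p.\ $B_{s+2}$ has mass at least $e^{\delta L/2}$ for every $z\in\mathcal Z$. It is covered by at most $X_s\le L$ excursions of $\eta$ in $B_s$. So $B_s$ contains all the cells of some slot. Choose one, let $x_z$ be its vertex corresponding to $0\in I$, and set $t_z=t$ if it is a trap and $t_z=0$ otherwise.

Apply Proposition \ref{P:bulk}(ii) in $G_n'$, to the annuli around $z$ and $z'$ up to radius comparable to $|z-z'|$. The comparison between the two maps and the series law then give, in $G_n$,
\begin{align}
\rho(x_z\lr\partial)&\ge t_z+s-C\delta L,\label{low1}\\
\rho(x_z\lr x_{z'})&\ge t_z+t_{z'}+2\big(s+\log|z-z'|\big)-C\delta L\qquad(z\ne z').\label{low2}
\end{align}

\paragraph{The resistance.} Take $\beta=0$ and $t=(d-C\delta)s/\kappa$, with $C$ large. By \eqref{thick} there is a trap, with probability tending to one. Letting $\delta\to0$ in \eqref{low1}, we get that $\max_x\rho(x\lr\partial)/\log n$ is asymptotically at least
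\[
\frac{1+(2-\alpha^2/2)/\kappa}{\gamma(Q-\alpha)} .
\]
If $\kappa<2(Q-2)$, take $\alpha=\gamma\psi(\kappa)<2$. Then $\kappa+2-\alpha^2/2=\alpha(Q-\alpha)$, and the value is $\psi(\kappa)/\kappa$. Otherwise let $\alpha\uparrow2$. In both cases we obtain $r_+$.

\paragraph{The free field.} Take $t=ds/(2\kappa)$. Let $\Xi_z=\tilde h_{e^{-s}}(z)+\sqrt{t_z}\,\xi_z$, where the $\xi_z$ are independent standard Gaussians. At least $e^{(d/2-C\delta)s}$ of the points in \eqref{thick} carry traps. So, with probability tending to one,
\[
\max_{z\in\mathcal Z}\Xi_z\ge\big(\beta+d/\sqrt{2\kappa}-C\delta\big)s .
\]
The variances are $O(L)$, so by Gaussian concentration the same bound holds for the mean over $\tilde h$ and $\xi$.

By \eqref{low2}, the variance of $\Xi_z-\Xi_{z'}$ is at most $\rho(x_z\lr x_{z'})+C\delta L$. Add independent Gaussians of variance $C\delta L$ to the variables $\sqrt{2\pi\sigma}\,\phi(x_z)$. This changes the expected maximum by at most $C\sqrt\delta L$, and the Sudakov--Fernique inequality then applies. So $M_n/\log n$ is asymptotically at least
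\[
\frac{\beta+(2-(\alpha^2+\beta^2)/2)/\sqrt{2\kappa}}{\gamma(Q-\alpha)} .
\]
If $\kappa<2-8/Q^2$, take $\beta=\sqrt{2\kappa}$ and $\alpha=\gamma\psi(\kappa)$. Then $\alpha^2+\beta^2=2Q\alpha-4<4$, and the value is $\psi(\kappa)/\sqrt{2\kappa}$. Otherwise let $(\alpha,\beta)$ tend to $(4/Q,\sqrt{4-16/Q^2})$. In both cases we obtain $\mathfrak m$.

\paragraph{The cover time.} We have shown that $M_n/\log n\to\mathfrak m$, and that the resistance diameter $R$ of $G_n$ is $O(\log n)$. Gaussian concentration gives the limit of $\max\phi/\log n$. Zhai's theorem \cite[Theorem 1.1]{Zhai} states that on a graph with edge set $E$, writing $M=\E\max\phi$,
\[
\PP\Big(\big|\tau_{\rm cov}-|E|M^2\big|\ge|E|\big(\sqrt{\lambda R}\,M+\lambda R\big)\Big)\le Ce^{-c\lambda}\qquad(\lambda\ge C).
\]
The theorem is stated for the rate-one continuous-time walk, which makes no difference at this precision. Since $G$ is a triangulation and $o(n)$ edges leave $[1,n]$, we have $|E|=(3+o(1))n$. This completes the proof of Theorem \ref{T:cover}. \qed

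\section{Harmonic measure from infinity}\label{S:hm}

\subsection{Proof of Theorem \ref{T:hm}}
Let $\hm_{0,x}(x)$ be the limit, as $v\to\infty$, of the probability that the walk from $v$ hits $x$ before $0$. By \cite[Lemma 7.4, Corollary 7.5 and Proposition 7.6]{BvE}, the limit points of $\widehat q$ form an interval whose ends are the lower and upper limits of $\hm_{0,x}(x)$.

\begin{lemma}\label{L:hm}
Let $\eps>0$ and fix a small $r$. With high probability, for every $x$ with $z_x\in K$ there are circles $\Gamma_0$ about $0$ and $\Gamma_x$ about $z_x$, with radii in $[r/2,r]$, such that
\[
\Big|\hm_{0,x}(x)-\frac{R_0}{R_0+R_x}\Big|\le\eps .
\]
Here $R_0$ and $R_x$ are the resistances from $0$ and $x$ to the exteriors of their circles.
\end{lemma}
\begin{proof}
Let $f$ be the potential of the unit current from $x$ to $0$, with $f(0)=0$ and $f(x)=R$. Then $f(v)\to R\,\hm_{0,x}(x)$ as $v\to\infty$. By Lemma \ref{L:osc}, we can choose the two circles, and a segment joining them on a ray from $0$, so that $f$ oscillates by at most $\omega=C(X+\sqrt{XR})$ on their union. Here $X=X(K',r')$ for a fixed compact set $K'\subset\DD\setminus\{0\}$ and a fixed small $r'$. By Proposition \ref{P:X} and \eqref{CM}, w.h.p.\ $X\le\delta^2L$.

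By recurrence and the maximum principle, the limit of $f$ lies between its extreme values on the circles. By optional stopping, $R_0$ is an average of $f$ over the cells that meet $\Gamma_0$, and $R_x$ is an average of $R-f$ over those that meet $\Gamma_x$. Therefore $|R-R_0-R_x|\le\omega$ and $|R\,\hm_{0,x}(x)-R_0|\le\omega$. Proposition \ref{P:upper} shows that $R_0+R_x$ is of order $L$. Hence so is $R$, and $\omega\le C\delta L$. Take $\delta$ small.
\end{proof}

Proposition \ref{P:upper} holds for both radii $r/2$ and $r$. So w.h.p., for all $x$ with $z_x\in K$,
\begin{equation}\label{hmb}
\frac1{1+(2-\gamma^2/2)r_+}-\eps\le\hm_{0,x}(x)\le\frac1{1+(2-\gamma^2/2)r_-}+\eps .
\end{equation}
The right side equals $\frac12+\frac\gamma4+\eps$. The function $\psi(\lambda)/\lambda$ has its unique minimum $1/(\gamma(Q-2))$ at $\lambda=2(Q-2)$. So $0<a\le\frac12-\frac\gamma4$, with equality exactly when $\kappa\ge2(Q-2)$.

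Now embed $G$ in the cone at level $0$. For integer $L$, let $\mathsf R_L$ be the largest $r$ with $\gamma h_r(0)+\gamma Q\log r=L$. Rescaling space by $\mathsf R_L$ turns this embedding into the cone at level $L$ \cite[Proposition 4.13]{DMS}. The variables $\log(\mathsf R_L/\mathsf R_{L-1})$ are identically distributed, with an exponential tail. So with $K=\{e^{-2}\le|w|\le e^{-1}\}$, the sets $\mathsf R_Le^{-k}K$, $0\le k\le\sqrt L$, almost surely cover a neighbourhood of infinity.

Rescale by $\mathsf R_Le^{-k}$, and condition on the radial part outside the unit disc. This gives an admissible field, whose level w.h.p.\ lies within $L^{3/4}$ of $L$. By Borel--Cantelli, \eqref{hmb} almost surely holds for all but finitely many $x$.

It remains to see that both bounds are approached. By the last claim of Proposition \ref{P:upper} and Lemma \ref{L:hm}, with probability tending to one some $x$ with $z_x\in\mathsf R_LK$ has $\hm_{0,x}(x)\ge\frac12+\frac\gamma4-\eps$. So this happens for infinitely many $L$, almost surely. Similarly, Theorem \ref{T:cover} and \eqref{place} give a compact set $K$ such that, for large $L$ and with probability at least $1-\eps$, some $x$ with $z_x\in\mathsf R_LK$ has $\hm_{0,x}(x)\le a+\eps$. This happens for infinitely many $L$ with probability at least $1-\eps$. Let $\eps\to0$. \qed

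\subsection{Proof of Theorem \ref{T:small}}
We first show that $\sigma\ge\sqrt3$ for $\gamma\le\sqrt2$. In this range the cells are topological discs and $G$ is dual to their tessellation, so $G$ can be drawn with each face inside its three cells. In a square $S$, take the minimisers for $e(S,v)$ in the two coordinate directions. Together they map the vertices to the plane, and agree with $z_x$ outside $V(S)$. Extend this map affinely over the faces. It moves points near and outside $\partial S$ by $o(1)$. By a degree argument, the images of the faces whose cells lie in $S$ therefore cover $S$ up to area $o(1)$. The area of a triangle is at most the sum of its squared sides divided by $4\sqrt3$, and each edge borders two faces. Hence $|S|\le\frac{2}{4\sqrt3}\cdot2\sigma|S|$, as claimed.

Next we build a cheap trap. Up to a constant factor, $Z=(B+\omega W,-B+\omega W)$, where $B$ and $W$ are independent Brownian motions and $\omega=\tan(\pi\gamma^2/8)$. Require the following in each cell $x$ with $|x|\le k$:
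\begin{itemize}
\item $W$ stays within $12$ of $-10|x|$, and within $1$ of it during the middle third of the cell and at the end further from time $0$;
\item during the middle third, $B$ has maximum in $[1,1+\omega]$ and minimum in $[-1-\omega,-1]$;
\item $|B|\le\frac12$ in the other two thirds, and $|B|\le\frac14$ at the ends.
\end{itemize}
Working outwards from time $0$, each cell satisfies this with conditional probability at least $c\omega^2$. For small $\omega$, both coordinates of $m_x$ are then within $2\omega$ of $-1-10\omega|x|$. So $[-j,j]$ is a bubble for every $1\le j\le k$, and $\R(0\lr\{-k,k\})\ge(k-1)/4$. It follows that $\kappa_0\le C\log(1/\gamma)$, and therefore $\kappa\le C\log(1/\gamma)$.

For small $\gamma$ this is less than $2(Q-2)$, so $r_+=\psi(\kappa)/\kappa$. The function $\psi$ is convex, with $\psi(0)=1$ and $\psi'(0)=1/(2-\gamma^2/2)$. Thus $(2-\gamma^2/2)r_+\ge1+1/\kappa$, which gives $a\le\frac12-c/\log(1/\gamma)$. \qed

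\end{document}
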